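\documentclass{amsart}

\usepackage{amssymb}

\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Qbar}{{\overline{\mathbb{Q}}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Explicit Noether--Lefschetz hypersurfaces]{Explicit
Noether--Lefschetz general hypersurfaces over the rational numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

Let $d\ge4$. According to the Noether--Lefschetz theorem, the Picard
group of a very general complex surface of degree $d$ in $\P^3$ is
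generated by a plane section. The words ``very general'' discard
countably many subvarieties of the parameter space, so the theorem says
nothing about any particular surface with rational coefficients.
Terasoma \cite{Te} proved that surfaces with this property exist over
$\Q$ in every degree; for related existence theorems see \cite{An},
\cite{MP}, and \cite{BBU}. Equations have been harder to come by.
Shioda \cite{Sh81} showed that
$w^d+x^{d-1}y+y^{d-1}z+z^{d-1}x=0$ has Picard number one when $d\ge5$
is prime, and his algorithm \cite{Sh86} decides the question for other
surfaces with four monomials. Van Luijk \cite{vL} found the first
explicit quartics, meeting a challenge attributed to Mumford. The
methods of \cite{vL}, \cite{AKR}, \cite{EJ}, and \cite{CS} treat one
degree at a time, by machine. We know of no earlier list of equations
that covers all degrees.

We give such a list, and we extend it to hypersurfaces of any dimension
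$n\ge2$. The proofs take place at a single prime $p$ and use no
computer. Tame inertia splits the cohomology into lines, and a
hypergeometric series measures the position of each line with respect
to the Hodge filtration. For surfaces the result reads as follows.

\begin{thm}\label{thm:surfaces}
Let $d\ge4$, and let $p\ge5$ be a prime not dividing $(d-1)^3+1$. Then
the surface
$$p\,(w^d+x^{d-1}y+y^{d-1}z+z^{d-1}w)+z^{d-1}x=0$$
is smooth, and its Picard group over $\C$ is generated by a plane
section.
\end{thm}

In general we control the coniveau of the cohomology and, for suitable
$p$, its endomorphisms. Part (b) below is a counterpart for
hypersurfaces of Zarhin's explicit Jacobians without extra
endomorphisms \cite{Za}.

\begin{thm}\label{thm:main}
Let $n\ge2$ and $d\ge3$ with $(n,d)\ne(2,3),(3,3)$. Put
$Q=(d-1)^{n+1}$ and $M=Q+(-1)^n$, and let $p\ge5$ be a prime not
dividing $M$. Let $X\subset\P^{n+1}_\Q$ be the hypersurface
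$$p\,\bigl(x_0^d+x_1^{d-1}x_2+\cdots+x_n^{d-1}x_{n+1}
+x_{n+1}^{d-1}x_0\bigr)+x_{n+1}^{d-1}x_1=0.$$
Then $X$ is smooth, and the primitive part $V$ of $H^n(X_\Qbar,\Q_p)$
has the following properties.
\begin{itemize}
\item[(a)] No non-zero class in $V$ is supported in codimension greater
than $\lfloor(n+1)/d\rfloor$. If $n$ is even, every Tate class in
$H^n(X_\Qbar,\Q_p(n/2))$ is a multiple of the class of a linear
section.
\item[(b)] Suppose also that $(n,d)\ne(3,4),(5,3)$, that
$p\equiv-1\pmod M$, and that $p>3Q^2$. Then every open subgroup of
$\Gal(\Qbar_p/\Q_p)$ acts absolutely irreducibly on $V$.
\end{itemize}
\end{thm}

The integer in (a) is the Hodge coniveau of the primitive cohomology.
In the situation of (b), a change of two coefficients makes the image of
$\Gal(\Qbar/\Q)$ open in the full group of similitudes of $V$
(Theorem~\ref{thm:open}).

Several ingredients are classical. The central fiber of our pencil is
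the hypersurface of \cite{Sh81} and \cite{Sh83}. The link between
pencils of this shape and hypergeometric functions is explained in
\cite{BCM}. The Hodge filtration on crystalline cohomology obstructs
cycles in \cite{BO}, \cite{MP}, and \cite{CS}. Enlarging a Galois image
by means of a prime of nodal reduction is the method of \cite{Ha}.

\section{A pencil of hypersurfaces}

\subsection{Notation}\label{ss:notation}
We fix $n$, $d$, $Q$, and $M$ as in Theorem~\ref{thm:main}, and we put
$$e=d-1,\qquad N=n+1,\qquad \kappa=\lfloor N/d\rfloor.$$
Thus $Q=e^N$ is either $27$ or at least $32$. The integer $M$ is
divisible by $d$ and prime to $e$.

For $a=(a_0,\dots,a_N)\in\Z^{N+1}$ write $x^a=\prod x_i^{a_i}$ and
$|a|=\sum a_i$. Let $A_0,\dots,A_N$ be the exponent vectors of
$$x_0^d,\quad x_1^ex_2,\quad\dots,\quad x_n^ex_N,\quad x_N^ex_1,$$
and let $\mu$ be that of $x_N^ex_0$. We consider the pencil
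$$Y_t\subset\P^N:\qquad F_t=\sum_{j=0}^Nx^{A_j}-t\,x^\mu=0.$$

The matrix with rows $A_j$ has determinant $dM$. Define rational numbers
$\alpha_j(a)$ by $a=\sum\alpha_j(a)A_j$; their sum is $|a|/d$. One checks
that $M\mu=\sum\gamma_jA_j$, where
$$\gamma_0=M/d,\qquad \gamma_j=(-1)^je^{N-j}\quad(1\le j\le n),\qquad
\gamma_N=Q.$$
In particular $\sum\gamma_j=M$ and $|\gamma_j|\le Q$.

Let $\Lambda$ be the lattice of those $a$ for which $d$ divides $|a|$,
and let $\Lambda^+\subset\Lambda$ consist of the vectors with positive
entries. The $A_j$ span a sublattice of index $M$ in $\Lambda$. The
linear form
$$k(a)=-\sum_{i=1}^N(-e)^{i-1}a_i=(-1)^NM\alpha_N(a)$$
is divisible by $M$ on this sublattice, and $k(\mu)\equiv1\pmod M$. It
therefore identifies the quotient with $\Z/M\Z$, and
$$\alpha_j(a)\equiv k(a)\gamma_j/M\pmod\Z\qquad(a\in\Lambda).$$
Let $S\subset\Z/M\Z$ be the set of classes not divisible by $d$. If
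$k(a)\in S$, then no $\alpha_j(a)$ is an integer. If $k(a)\notin S$, then
$d$ divides $a_0$.

\begin{lemma}\label{lem:smooth}
Put $\lambda_0=M^M\prod_j\gamma_j^{-\gamma_j}$.
\begin{itemize}
\item[(i)] $Y_0$ is smooth over $\Z[1/M]$.
\item[(ii)] In characteristic prime to $eM$, the fiber $Y_t$ is smooth
unless $t^M=\lambda_0$.
\item[(iii)] Over $\C$, if $t^M=\lambda_0$ then $Y_t$ has exactly one
singular point. It is an ordinary double point, and the total space of
the pencil is smooth there.
\end{itemize}
\end{lemma}

\begin{proof}
At a singular point, the equations $x_i\partial_iF_t=0$ say that
$\sum x^{A_j}A_j=tx^\mu\mu$. Hence $x^{A_j}=\gamma_j\rho$ for all $j$,
where $\rho=tx^\mu/M$.

Suppose that $\rho=0$. Then $x_0=0$, and any two cyclically consecutive
variables among $x_1,\dots,x_N$ have product zero. For $i\ge1$ the
derivative $\partial_iF_t$ then reduces to the $e$-th power of the
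variable preceding $x_i$. So all coordinates vanish, which is absurd.
This proves (i).

If $\rho\ne0$, the identity $(x^\mu)^M=\prod(x^{A_j})^{\gamma_j}$ gives
$t^M=\lambda_0$, whence (ii). Conversely, for such $t$ there is exactly
one point of the torus at which $x^{A_0},\dots,x^{A_N},tx^\mu$ are
proportional to $\gamma_0,\dots,\gamma_N,M$. This is because the $A_j$ and
$\mu$ generate $\Lambda$ subject to the single relation
$M\mu=\sum\gamma_jA_j$. The vector $\mathbf 1=(1,\dots,1)$ is isotropic for
the non-degenerate form $\sum\gamma_jy_j^2-My^2$. In logarithmic
coordinates, the Hessian at our point is a non-zero multiple of the
induced form on $\mathbf 1^\perp/\C\mathbf 1$, so it is non-degenerate.
Finally, $\partial F_t/\partial t=-x^\mu$ does not vanish there.
\end{proof}

\subsection{Residues}\label{ss:residues}
We now work in characteristic zero. For $Y_t$ smooth, let $H_t$ be the
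primitive part of $H^n_{\rm dR}(Y_t)$. Let $\Omega$ be the usual
$N$-form $\sum(-1)^ix_i\,dx_0\cdots\widehat{dx_i}\cdots dx_N$. For
$a\in\Lambda^+$ with $|a|=md$, put
$$\omega_a(t)=(m-1)!\,\Res\frac{x^a\,\Omega}{x_0\cdots x_N\,F_t^{\,m}}
\in H_t,$$
and abbreviate $\omega_a=\omega_a(0)$. By \cite{Gr}, these classes span
$H_t$, and $\omega_a(t)$ lies in the step $\Fil^{N-m}$ of the Hodge
filtration. For the Gauss--Manin connection we have
\begin{equation}\label{eq:GM}
\nabla_{d/dt}\,\omega_a(t)=\omega_{a+\mu}(t).
\end{equation}
Griffiths' reduction of the order of the pole, applied to
$x^a\,x_i\partial_iF_0$, gives
$\sum_j(A_j)_i\,\omega_{a+A_j}=a_i\,\omega_a$ for all $i$. In other words,
\begin{equation}\label{eq:contiguity}
\omega_{a+A_j}=\alpha_j(a)\,\omega_a.
\end{equation}

\begin{lemma}\label{lem:lines}
If $k(a)\notin S$ then $\omega_a=0$. For $k\in S$, the classes $\omega_a$
with $k(a)=k$ are non-zero and span a line $D_k$, and
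$H_0=\bigoplus_{k\in S}D_k$. If $k(a)=k(b)\in S$, then
$$\omega_b=\prod_{j=0}^N\frac{\Gamma(\alpha_j(b))}{\Gamma(\alpha_j(a))}
\cdot\omega_a.$$
\end{lemma}

\begin{proof}
If $d$ divides $a_0$, then $\omega_a$ is unchanged when $x_0$ is
multiplied by a $d$-th root of unity. The quotient of $Y_0$ by this action
is $\P^n$, so the primitive class $\omega_a$ vanishes.

If $k(a)=k(b)\in S$, we can reach a common vector from $a$ and from $b$ by
adding non-negative multiples of the $A_j$. The factors
in~\eqref{eq:contiguity} are non-zero along the way, and the displayed
formula follows. So each $k\in S$ contributes at most a line to $H_0$.
The remaining assertions hold because
$$\dim H_0=\bigl(e^{n+2}+(-1)^ne\bigr)/d=eM/d=\#S.\qedhere$$
\end{proof}

\subsection{Hodge types}\label{ss:types}
The rest of this section is needed only for Theorem~\ref{thm:main}(b) and
Theorem~\ref{thm:open}. Write $\{\,\cdot\,\}$ for the fractional part. For
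$k\in S$ put
$$a(k)=\sum_j\{k\gamma_j/M\}A_j,\qquad \delta(k)=|a(k)|/d,\qquad
\eps_k=\omega_{a(k)}.$$
Then $a(k)$ is an element of $\Lambda^+$ of class $k$ with all entries in
$[1,e]$, and $a(k)+a(-k)=(d,\dots,d)$. Hence
$\delta(-k)=n+2-\delta(k)$. We give $S$ the cyclic order inherited from
$\Z/M\Z$.

\begin{lemma}\label{lem:delta}
\begin{itemize}
\item[(i)] $\max\delta-\min\delta=n-2\kappa$.
\item[(ii)] If $k'$ is the successor of $k$ in $S$, then
$\delta(k')\ge\delta(k)-1$.
\item[(iii)] There is no non-zero $j\in\Z/M\Z$ such that $S+j=S$ and
$\delta(k+j)=\delta(k)$ for all $k\in S$.
\end{itemize}
\end{lemma}

\begin{proof}
Regard $(a_1,\dots,a_N)\in[1,e]^N$ as a string of digits in base $-e$,
with digit sum $s$. The integer $k(a)$ then runs once through $Q$
consecutive values. These are $0,\dots,M$ if $n$ is odd and
$1-M,\dots,-1$ if $n$ is even. So each $k\in S$ has a unique string, which
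is that of $a(k)$. Moreover $k\equiv-s\pmod d$ and
$\delta(k)=\lceil s/d\rceil$.

It follows that every vector in $\Lambda\cap[1,e]^{N+1}$ is an $a(k)$.
Thus $\min\delta=\kappa+1$ and $\max\delta=N-\kappa$, which gives (i).

To pass from $k$ to $k+1$, find the first index $i$ that is odd with
$a_i>1$ or even with $a_i<e$. Lower $a_i$ by one if $i$ is odd, and raise
it by one if $i$ is even. In all earlier places interchange the digits $1$
and $e$. This changes $s$ by $-1$ if $i$ is odd and by $+e$ if $i$ is
even. Consecutive elements of $S$ are at most two steps apart, so (ii)
holds except possibly for $k=-1$ and $k'=1$. There the strings give
$\delta(1)=\lfloor n/2\rfloor+1$, so $\delta(-1)-\delta(1)$ is $0$ or $1$.

Suppose that $j$ is as in (iii). Then $d$ divides $j$, and we may take $j$
to be a divisor of $M$ with $j\le M/2$. Since $a_0\equiv k\pmod d$, the
function $s=d\delta-a_0$ on $S$ also has period $j$. Among the strings
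with $a_1=1$ and $a_2<e$, the sum $s$ takes $n(e-1)\ge4$ consecutive
values. Choose one with $s\not\equiv0,1\pmod d$, and let $k$ be the
corresponding integer. Then $k,k+1\in S$ and $s(k+1)-s(k)=e$.

For one of the two integers $k'=k\pm j$, both $k'$ and $k'+1$ lie in the
range above. By periodicity $s(k'+1)-s(k')=e$, so the string of $k'$ also
has $a_1=1$. Therefore $k\equiv k'\equiv-1\pmod e$. This makes $e$ a
divisor of $j$, and hence of $M$, which is false.
\end{proof}

\section{Twists and their $p$-adic periods}

\subsection{Notation}\label{ss:twists}
Let $p\ge5$ be a prime not dividing $M$, and let $v$ be the valuation on
$\Qbar_p$ with $v(p)=1$. For $u,u'\in\Q_p^\times$, consider
$$X_{u,u'}:\qquad x_0^d+x_1^ex_2+\cdots+x_n^ex_N+x_N^e(ux_1+u'x_0)=0,$$
and put $\lambda=(-u')^M/u^Q$. In this section and the next we assume that
\begin{equation}\label{eq:hyp}
v(\lambda)\ge Q\qquad\text{and}\qquad\gcd(v(\lambda),M)=1.
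\end{equation}
Then $v(u)$ is prime to $M$. Let $L_0$ be the unramified extension of
$\Q_p$ generated by the $M$-th roots of unity. Let $L=L_0(\theta)$, where
$\theta^M=u$. It is totally ramified of degree $M$ over $L_0$. The diagonal
substitution $x^a\mapsto\theta^{-M\alpha_N(a)}x^a$ identifies $X_{u,u'}$
over $L$ with $Y_t$, where
$$t=-u'\theta^{-Q},\qquad t^M=\lambda.$$
Since $v(t)\ge Q/M>1/2$, the hypersurface $Y_t$ has the same reduction as
$Y_0$. By Lemma~\ref{lem:smooth}(i) it is smooth over the integers of $L$.

Let $V$ be the primitive part of the $p$-adic \'etale cohomology of
$X_{u,u'}$ over $\Qbar_p$. By the crystalline comparison theorem
\cite{Fa}, $V$ is crystalline over $L$. Fontaine's module
$D=D_{{\rm cris},L}(V)$ is the primitive crystalline cohomology of the
special fiber, so that
$$D=H_0\otimes L_0=\bigoplus_{k\in S}D_k.$$
Here $D_k$ is now a line over $L_0$. The space $D$ carries a semilinear
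Frobenius $\varphi$ and a commuting linear action of $\Gal(L/L_0)$. From
now on $\Fil$ denotes the filtration on $D\otimes_{L_0}L$ that comes from
$Y_t$. Under the cup product $\langle\ ,\ \rangle$, the subspaces
$\Fil^i$ and $\Fil^{N-i}$ are orthogonal.

\begin{prop}\label{prop:structure}
\begin{itemize}
\item[(i)] There is a faithful character $\chi$ of $\Gal(L/L_0)$ such that
this group acts on $D_k$ by $\chi^k$. Consequently every stable subspace of
$D$ is a sum of lines $D_k$. Also $\varphi(D_k)=D_{pk}$, and $D_k$ pairs
non-trivially with $D_{-k}$ and with no other line.
\item[(ii)] For $a\in\Lambda^+$, the series
$$\eta_a=\sum_{l\ge0}\frac{t^l}{l!}\,\omega_{a+l\mu}$$
converges to an element of $\Fil^{N-|a|/d}$.
\end{itemize}
\end{prop}

\begin{proof}
An element $\sigma$ with $\sigma\theta=\zeta\theta$ acts on
$X_{u,u'}\otimes L$ through the second factor. This action extends to the
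smooth model $Y_t$. On the special fiber it induces the automorphism
$x^a\mapsto\zeta^{\pm k(a)}x^a$, where the sign is independent of $a$ and
$\sigma$. The latter lifts to $Y_0$ and multiplies $\omega_a$ by
$\zeta^{\pm k(a)}$. Now (i) follows from the functoriality of the
comparison theorem.

Since $v(t)>1/(p-1)$, the ideal generated by $t$ has topologically
nilpotent divided powers. The crystalline isomorphism from $H_t$ to
$H_0\otimes L$ is then given by the Taylor series of the Gauss--Manin
connection \cite{BO}. By~\eqref{eq:GM} it sends $\omega_a(t)$ to $\eta_a$,
which proves (ii).
\end{proof}

Each coordinate of $\eta_a$ is a hypergeometric series in $\lambda$, times
a power of $t$. We show that the first term of each series dominates.

\begin{prop}\label{prop:nonzero}
Let $a\in\Lambda^+$ satisfy $0<\alpha_j(a)\le1$ for all $j$. Let $k\in S$,
and let $l$ be the integer with $0\le l<M$ and $k(a)+l\equiv k\pmod M$. Then
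the component of $\eta_a$ in $D_k\otimes L$ is
$$(1+\xi)\,\frac{t^l}{l!}\,\omega_{a+l\mu}\qquad\text{with }v(\xi)>0.$$
In particular it is not zero.
\end{prop}

\begin{proof}
Put $\beta_j=\alpha_j(a+l\mu)$. By Lemma~\ref{lem:lines} the component has
the stated shape, with $\xi=\sum_{i\ge1}r_i\lambda^i$ and
$$r_i=\frac{l!}{(l+Mi)!}\prod_{j=0}^N
\frac{\Gamma(\beta_j+i\gamma_j)}{\Gamma(\beta_j)}.$$
Each of these $n+3$ quotients is the product of an arithmetic progression
of difference one, or the inverse of such a product. Since
$\sum\gamma_j=M$, the numerator and the denominator of $r_i$ have equally
many terms.

Multiply the terms of the $\Gamma$-quotients by the $p$-adic unit $M$. All
terms are then non-zero integers of absolute value at most
$$M+(l+Mi)Q\le3Q^2i.$$
In a progression of length $T$ whose difference is prime to $p$, the
number of terms divisible by $p^m$ differs from $T/p^m$ by less than one.
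So, for each $m$, the denominator has at most $n+2$ more terms divisible
by $p^m$ than the numerator. It follows that
$$v(r_i)\ge-(n+2)\log_p(3Q^2i)\ge-i\,(n+2)\log_5(3Q^2).$$

In view of~\eqref{eq:hyp}, it remains to see that
$(n+2)\log_5(3Q^2)<Q$. If $Q=27$, then $n=2$ and the left side is less
than $20$. If $Q\ge32$, then $\log_5(3Q^2)<\log_2Q$ and
$n+2\le1+\log_2Q$, while $(1+\log_2Q)\log_2Q<Q$.
\end{proof}

\section{Subrepresentations and endomorphisms}

We keep the hypotheses of Section~\ref{ss:twists}, and we write
$G_p=\Gal(\Qbar_p/\Q_p)$. For a subrepresentation $W\subset V$, let
$D(W)\subset D$ be the corresponding submodule.

\begin{thm}\label{thm:coniveau}
If $W\subset V$ is $G_p$-stable and $D(W)\otimes L\subset\Fil^{\kappa+1}$,
then $W=0$.
\end{thm}

\begin{proof}
Put $b=(\kappa+1)d-N$, so that $1\le b\le d$, and let $a=(b,1,\dots,1)$.
Then $\alpha_0(a)=b/d$, and the other $\alpha_j(a)$ equal $1/d$. The vector
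$\eta_a$ lies in $\Fil^{N-\kappa-1}$, so it is orthogonal to $D(W)$. If
$W\ne0$, then $D(W)$ contains some $D_k$ by
Proposition~\ref{prop:structure}(i). The component of $\eta_a$ in
$D_{-k}\otimes L$ must then vanish, contrary to
Proposition~\ref{prop:nonzero}.
\end{proof}

\subsection{The case $p\equiv-1\pmod M$}\label{ss:minus}
For the rest of this section, assume also that
$$p\equiv-1\pmod M,\qquad p>3Q^2,\qquad n-2\kappa\ge2.$$
The last condition removes only the pairs $(n,d)=(3,4)$ and $(5,3)$.

We first describe the integral cohomology of $Y_0$. With cyclic indices,
for $i\ge1$ we have
$$\partial_iF_0=x_{i-1}^{e-1}\cdot x_{i-1}+(e\,x_i^{e-2}x_{i+1})\cdot x_i,$$
and $\partial_0F_0=d\,x_0^{e-1}\cdot x_0$. The determinant of this matrix
of coefficients is $dM\prod x_i^{d-2}$. By a standard property of complete
intersections, it generates the socle of the Jacobian ring of $F_0$ over
$\F_p$. The monomials $x^{a(k)}/(x_0\cdots x_N)$ divide $\prod x_i^{d-2}$,
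so they are non-zero in that ring. They lie in distinct eigenspaces for the
diagonal automorphisms, and there are $\dim H_0$ of them. Hence they form a
basis of the sum of the graded pieces that compute $H_0$.

Griffiths' description of the primitive cohomology requires division only
by $d$ and by integers up to $N$, so it is valid over $\Z_p$ (see
\cite[\S3]{AKR}). Thus the $\eps_k$ form a basis of the primitive de Rham
cohomology of $Y_0$ over $\Z_p$, adapted to the Hodge filtration of $Y_0$.
Poincar\'e duality and Mazur's theorem \cite{Ma} now give
\begin{equation}\label{eq:units}
\langle\eps_k,\eps_{-k}\rangle=\text{unit},\qquad
\varphi(\eps_k)=\text{unit}\cdot p^{N-\delta(k)}\,\eps_{-k}.
\end{equation}

Write $\eta_k$ for $\eta_{a(k)}$. If $0\le l<M$ and $k+l\in S$, then
Lemma~\ref{lem:lines} expresses $\omega_{a(k)+l\mu}/l!$ as a multiple of
$\eps_{k+l}$. The coefficient is built by multiplication and division from
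integers of absolute value less than $3Q^2$, so it is a unit. By
Proposition~\ref{prop:nonzero},
\begin{equation}\label{eq:eta}
\eta_k=\sum_{0\le l<M,\ k+l\in S}\text{unit}\cdot t^l\,\eps_{k+l}
\ \in\ \Fil^{N-\delta(k)}.
\end{equation}

\begin{lemma}\label{lem:diagonal}
An endomorphism of $D$ that preserves $\Fil$ and every $D_k$ is a scalar.
\end{lemma}

\begin{proof}
If not, one of its eigenprojectors is the projector $\pi$ onto
$\bigoplus_{k\in\Sigma}D_k$ for a non-empty proper subset $\Sigma$ of $S$.
This projector preserves $\Fil$.

Let $k,k'\in S$ satisfy $\delta(k)<\delta(k')$. The vectors $\pi\eta_k$ and
$\eta_{-k'}$ lie in $\Fil^{N-\delta(k)}$ and $\Fil^{\delta(k')-1}$
respectively, so $\langle\pi\eta_k,\eta_{-k'}\rangle=0$. Let $[k,k']$ be
the arc of $\Z/M\Z$ running from $k$ up to $k'$, and let $l<M$ be its
length. By \eqref{eq:units} and~\eqref{eq:eta}, the pairing is a sum of one
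term for each $m\in\Sigma$. That term has valuation $l\,v(t)$ if
$m\in[k,k']$, and $(l+M)\,v(t)$ otherwise. So the arc cannot contain
exactly one element of $\Sigma$. Using $1-\pi$, we get the same statement
for $S\setminus\Sigma$.

Cut the cyclically ordered set $S$ into maximal runs contained in $\Sigma$
or in its complement. Let $I'$ be the run following $I$. By the preceding
paragraph,
$$\min_I\delta\ \ge\ \delta(\text{first element of }I'),\qquad
\delta(\text{last element of }I)\ \ge\ \max_{I'}\delta.$$
So the minimum and the maximum of $\delta$ on a run do not increase as we
go around the circle, and they are therefore constant. It follows that each
run begins at the minimum of $\delta$ on $S$ and ends at the maximum. In
passing from one run to the next, $\delta$ thus drops by $n-2\kappa\ge2$.
This contradicts Lemma~\ref{lem:delta}(ii).
\end{proof}

\begin{thm}\label{thm:irreducible}
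Under the hypotheses of Section~\ref{ss:minus}, every open subgroup of
$G_p$ acts absolutely irreducibly on $V$.
\end{thm}

\begin{proof}
Let $W\subset V$ be $G_p$-stable. Then $D(W)=\bigoplus_{k\in\Sigma}D_k$ for
some $\Sigma$, and $\Sigma=-\Sigma$ because $D(W)$ is stable under
$\varphi$. So the cup product is non-degenerate on $W$. The orthogonal
projector onto $W$ commutes with $G_p$, and Lemma~\ref{lem:diagonal} shows
that it is $0$ or $1$. Thus $V$ is irreducible.

Let $G'$ be an open normal subgroup of $G_p$. By Clifford's theorem $V$ is
semisimple as a representation of $G'$. It suffices to show that the
semisimple algebra $\End_{G'}(V)$ is $\Q_p$. This algebra is a
subrepresentation of $\End(V)$ on which $G_p$ acts through a finite
quotient. Hence
$$C=D_{{\rm cris},L}(\End_{G'}(V))$$
is a subalgebra of $\End(D)$ whose elements preserve $\Fil$. It is stable
under inertia, under conjugation by $\varphi$, and under taking adjoints.
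The trace form is non-degenerate on $C$, since it is so on $\End_{G'}(V)$.

Inertia gives a grading $C=\bigoplus C_j$, where $C_j$ maps $D_k$ into
$D_{k+j}$; we set $D_k=0$ for $k\notin S$. By Lemma~\ref{lem:diagonal},
$C_0=L_0$. Suppose that $\tau\in C_j$ is non-zero and $j\ne0$. There is a
$\tau'\in C_{-j}$ such that $\tau\tau'$ has non-zero trace, and this
product is a scalar. So $\tau$ is invertible, $S+j=S$, and the spaces $C_j$
and $C_{-j}$ are lines.

Write $\tau\eps_k=b_k\eps_{k+j}$ and $\nu_k=v(b_k)$. The adjoint of $\tau$
lies in $C_j$, so it equals $\pm\tau$. By~\eqref{eq:units},
$\nu_k=\nu_{-k-j}$. Next, $\varphi\tau\varphi^{-1}$ lies in $C_{-j}$, so
$\tau\varphi\tau=c\,\varphi$ for some $c\in L_0^\times$. Applying this
identity to $\eps_k$ and using~\eqref{eq:units}, we obtain
$$2\nu_k=v(c)+\delta(k+j)-\delta(k).$$
Hence any two of the $\nu_k$ differ by at most $n$.

The differences $\delta(k+j)-\delta(k)$ have sum zero, and by
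Lemma~\ref{lem:delta}(iii) they do not all vanish. Choose $k$ with
$\delta(k)<\delta(k+j)$. Since $\tau$ preserves $\Fil$, we have
$\langle\tau\eta_k,\eta_{-k-j}\rangle=0$. By~\eqref{eq:eta}, this pairing is
a sum of one term for each $m\in S$. The term $m=k$ has valuation $\nu_k$.
Every other term has valuation
$$\nu_m+Mv(t)\ \ge\ \nu_k-n+Q\ >\ \nu_k.$$
This is a contradiction, so $C=L_0$.
\end{proof}

\section{Hypersurfaces over $\Q$}

We now apply the local results to equations with rational coefficients.

\subsection{Proof of Theorem~\ref{thm:main}}
The hypersurface of the theorem is $X_{u,u'}$ with $u=1/p$ and $u'=1$.
Thus $\lambda=\pm p^Q$, and~\eqref{eq:hyp} holds because $Q$ is prime to
$M$. In particular $X$ is smooth.

The primitive classes supported in codimension at least $\kappa+1$ form a
Galois-stable subspace $W\subset V$. By \cite[8.2.8]{De}, $W$ lies in a sum
of images of Gysin maps from smooth projective varieties of dimension at
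most $n-\kappa-1$. These maps are defined over a number field, and their de
Rham realizations land in $\Fil^{\kappa+1}$. Theorem~\ref{thm:coniveau}
gives $W=0$.

Suppose that $n$ is even. The primitive Tate classes correspond to a
subrepresentation $W$ such that Galois acts on $W(n/2)$ through a finite
quotient. Hence $D(W)\otimes L\subset\Fil^{n/2}$. Since $(n,d)\ne(2,3)$ we
have $\kappa<n/2$, and again $W=0$. This proves (a). Part (b) is
Theorem~\ref{thm:irreducible}. \qed

\subsection{Proof of Theorem~\ref{thm:surfaces}}
Take $n=2$ and $(x_0,x_1,x_2,x_3)=(w,x,y,z)$. By
Theorem~\ref{thm:main}(a) the Picard number over $\Qbar$, and therefore
over $\C$, is one. By the Lefschetz hyperplane theorem, the Picard group is
torsion-free and the plane section is not divisible in it. \qed

\subsection{Examples}
For surfaces, $M=d(d^2-3d+3)$. A prime $p\equiv2\pmod3$ never divides the
second factor. So $p=5$ serves whenever $5$ does not divide $d$. For
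instance, the K3 surface
$$5(w^4+x^3y+y^3z+z^3w)+z^3x=0$$
has Picard number one. Five monomials are the fewest possible for a
quartic. Indeed, a smooth quartic with four monomials has a transcendental
lattice with complex multiplication (see \cite{Sh86}), so its Picard number
is even.

In every even dimension, Theorem~\ref{thm:main}(a) shows that each
algebraic cycle on $X_\C$ is homologous to a rational multiple of a linear
section. For $n\ge4$ the argument gives no information about Hodge classes
that are not known to be Tate classes.

\subsection{Open Galois images}
Let $n$, $d$, and $p$ be as in Section~\ref{ss:minus}, and let $\ell$ be a
prime not dividing $peM$. With $\lambda_0$ as in Lemma~\ref{lem:smooth}, put
$$\lambda=\lambda_0\,\frac{p^Q}{p^Q+\ell},\qquad u=\lambda^{(-1)^n}.$$

\begin{thm}\label{thm:open}
The hypersurface
$$x_0^d+x_1^{d-1}x_2+\cdots+x_n^{d-1}x_{n+1}
+u\,x_{n+1}^{d-1}(x_1-x_0)=0$$
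is smooth. Let $V$ be its primitive $p$-adic cohomology. The image of
$\Gal(\Qbar/\Q)$ is open in the group of similitudes of the cup product on
$V$.
\end{thm}

\begin{proof}
This is $X_{u,-u}$, whose parameter is $u^{M-Q}=\lambda$. Since
$v(\lambda)=Q$, it is smooth and Theorem~\ref{thm:irreducible} applies. Let
$G$ be the Zariski closure of the Galois image. Its identity component acts
absolutely irreducibly. So the derived Lie algebra $\mathfrak g$ of $G$ is
semisimple, acts absolutely irreducibly, and preserves the cup product.

By Lemma~\ref{lem:smooth}(ii), the family $X_{u,-u}$ is smooth over the
complement of $\{0,\lambda_0\}$ in the affine $\lambda$-line over
$\Z_\ell$. At our point, $\lambda-\lambda_0$ has $\ell$-adic valuation one.
By Abhyankar's lemma, inertia at $\ell$ has the same image as the geometric
local monodromy group at $\lambda_0$. By Lemma~\ref{lem:smooth}(iii), the
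latter is generated by the Picard--Lefschetz transformation of a single
node. The vanishing cycle is non-zero, because the vanishing cycles of
hypersurfaces of given degree and dimension are conjugate up to sign and
span the primitive cohomology. Thus $G$ contains an element $g$ with $g-1$
of rank one.

A theorem of Kazhdan--Margulis, Gabber, and Beukers--Heckman
\cite[Ch.~1]{Ka} states that an irreducible semisimple subalgebra of
$\mathfrak{sl}(V)$ normalized by such an element is $\mathfrak{sl}(V)$,
$\mathfrak{so}(V)$, or $\mathfrak{sp}(V)$. So $\mathfrak g$ is the full Lie
algebra of the cup product. By Chevalley's theorem on algebraic hulls, the
Lie algebra of the Galois image contains $\mathfrak g$. Finally, the
similitude character is a non-zero power of the cyclotomic character, so it
has open image.
\end{proof}

\begin{thebibliography}{BBU}

\bibitem[AKR]{AKR}
T.~G. Abbott, K.~S. Kedlaya, and D.~Roe, \emph{Bounding Picard numbers of
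surfaces using $p$-adic cohomology}, Arithmetics, geometry, and coding
theory (AGCT 2005), S\'emin. Congr. \textbf{21}, Soc. Math. France, 2010.

\bibitem[An]{An}
Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ.
Math. IH\'ES \textbf{83} (1996).

\bibitem[BBU]{BBU}
G.~Baldi, G.~Binyamini, and D.~Urbanik, \emph{Algebraic Hodge generic
points are dense}, arXiv:2606.08882.

\bibitem[BO]{BO}
P.~Berthelot and A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology.~I},
Invent. Math. \textbf{72} (1983).

\bibitem[BCM]{BCM}
F.~Beukers, H.~Cohen, and A.~Mellit, \emph{Finite hypergeometric
functions}, Pure Appl. Math. Q. \textbf{11} (2015).

\bibitem[CS]{CS}
E.~Costa and E.~C. Sert\"oz, \emph{Effective obstruction to lifting Tate
classes from positive characteristic}, Arithmetic geometry, number theory,
and computation, Simons Symp., Springer, 2021.

\bibitem[De]{De}
P.~Deligne, \emph{Th\'eorie de Hodge.~III}, Publ. Math. IH\'ES \textbf{44}
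(1974).

\bibitem[EJ]{EJ}
A.-S. Elsenhans and J.~Jahnel, \emph{The Picard group of a K3 surface and
its reduction modulo $p$}, Algebra Number Theory \textbf{5} (2011).

\bibitem[Fa]{Fa}
G.~Faltings, \emph{Crystalline cohomology and $p$-adic
Galois-representations}, Algebraic analysis, geometry, and number theory,
Johns Hopkins Univ. Press, 1989.

\bibitem[Gr]{Gr}
P.~A. Griffiths, \emph{On the periods of certain rational integrals.~I,
II}, Ann. of Math. (2) \textbf{90} (1969).

\bibitem[Ha]{Ha}
C.~Hall, \emph{An open-image theorem for a general class of abelian
varieties}, Bull. Lond. Math. Soc. \textbf{43} (2011).

\bibitem[Ka]{Ka}
N.~M. Katz, \emph{Exponential sums and differential equations}, Ann. of
Math. Stud. \textbf{124}, Princeton Univ. Press, 1990.

\bibitem[vL]{vL}
R.~van Luijk, \emph{K3 surfaces with Picard number one and infinitely many
rational points}, Algebra Number Theory \textbf{1} (2007).

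\bibitem[MP]{MP}
D.~Maulik and B.~Poonen, \emph{N\'eron--Severi groups under
specialization}, Duke Math. J. \textbf{161} (2012).

\bibitem[Ma]{Ma}
B.~Mazur, \emph{Frobenius and the Hodge filtration (estimates)}, Ann. of
Math. (2) \textbf{98} (1973).

\bibitem[Sh81]{Sh81}
T.~Shioda, \emph{On the Picard number of a complex projective variety},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{14} (1981).

\bibitem[Sh83]{Sh83}
T.~Shioda, \emph{Algebraic cycles on a certain hypersurface}, Algebraic
geometry (Tokyo/Kyoto, 1982), Lecture Notes in Math. \textbf{1016},
Springer, 1983.

\bibitem[Sh86]{Sh86}
T.~Shioda, \emph{An explicit algorithm for computing the Picard number of
certain algebraic surfaces}, Amer. J. Math. \textbf{108} (1986).

\bibitem[Te]{Te}
T.~Terasoma, \emph{Complete intersections with middle Picard number $1$
defined over $\Q$}, Math. Z. \textbf{189} (1985).

\bibitem[Za]{Za}
Yu.~G. Zarhin, \emph{Hyperelliptic Jacobians without complex
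multiplication}, Math. Res. Lett. \textbf{7} (2000).

\end{thebibliography}

\end{document}
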